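\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ha}{ha}

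\title[The $p$-adic Gross--Zagier formula at non-split primes]{The $p$-adic Gross--Zagier formula at non-split primes for modular forms of finite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $p$-adic Gross--Zagier formula for a newform of weight two twisted by a non-trivial ring class character, under the Heegner hypothesis, at every odd prime $p$ of good reduction.
The form may be non-ordinary or of critical slope, $p$ may be inert or ramified in the imaginary quadratic field, and the character may be ramified at $p$.
\end{abstract}

\maketitle

\section{Introduction}

The $p$-adic Gross--Zagier formula expresses the central derivative of a Rankin--Selberg $p$-adic $L$-function as the $p$-adic height of a Heegner point.
Its known proofs require either that the modular form be ordinary at $p$, or that $p$ split in the imaginary quadratic field $K$.
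In this paper we remove both hypotheses at once.

The first such formula is due to Perrin-Riou \cite{PR}, who assumed both.
Nekov\'a\v{r} \cite{Nek} extended it to higher weight, and Howard \cite{How} to characters of $p$-power conductor.
Disegni treated Shimura curves \cite{Dis1} and then non-split primes \cite{Dis2}, always for (potentially) ordinary forms.
For split $p$, Kobayashi \cite{Kob} proved the supersingular case and B\"uy\"ukboduk--Pollack--Sasaki \cite{BPS} the case of critical slope; see \cite{BN} for a recent proof through the formula of Bertolini--Darmon--Prasanna.
When the character $\chi$ is trivial, the $L$-function factors over $\Q$, and one can reach inert primes by changing $K$, as in \cite{Kob}.
This is impossible when $\chi^2\neq1$. To our knowledge, no formula was then available for a non-split prime and a non-unit Hecke eigenvalue.

There are two obstacles.
The first is that the $p$-adic $L$-function is not determined by its values in weight two. We define it over a Coleman family, using the $p$-adic iteration of the Gauss--Manin connection of Andreatta--Iovita \cite{AI} and Graham--Pilloni--Rodrigues Jacinto \cite{GPR}.
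The second, and the main one, is to show that the local heights at $p$ do not contribute.

\begin{assumption}\label{ass}
Let $f\in S_2(\Gamma_0(N))$ be a normalised newform and $p\nmid N$ an odd prime.
\begin{enumerate}
\item $K$ is an imaginary quadratic field, of discriminant $D$, in which every prime factor of $N$ splits.
\item $\chi\neq1$ is a ring class character of $K$ whose conductor $c$ is prime to $N$.
\item $\alpha,\beta$ are the roots of $X^2-a_p(f)X+p$, and $f_\alpha=f(q)-\beta f(q^p)$ is \emph{non-critical}: its generalised eigenspace among overconvergent forms of weight $2$ and tame level $\Gamma_0(N)$ is a line.
\end{enumerate}
\end{assumption}

One has $\alpha\ne\beta$ by \cite{CE}. Condition (3) is automatic if $\ord_p\alpha<1$ \cite{Col96}.
If $\ord_p\alpha=1$, it holds when the Galois representation of $f$ does not split at $p$ \cite{Bel}. In particular it holds for both roots when $f$ comes from an elliptic curve without complex multiplication \cite[IV, Appendix]{Ser}.

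Put $\Delta=|D|c^2$ and
\[
\mathscr E(\varpi_1,\varpi_2;X)=\prod_{\fp\mid p,\ \fp\nmid c}\ \prod_{i=1,2}\bigl(1-\chi(\fp)(\varpi_iX)^{\deg\fp}\bigr).
\]
Let $\mathbf f$ be the Coleman family through $f_\alpha$. For large integers $k$ close to $2$, it specialises to the stabilisation of a newform $f_k$ of level $N$ at a root $\alpha_k$. Let $\beta_k$ be the other root.

\begin{theorem}\label{thm:L}
There is a unique germ of analytic function $\mathscr L_p(k,s)$ at $(2,1)$ such that
\[
\mathscr L_p(k,j)=\frac{\mathscr E(p^{k-1-j},p^{j-1};\alpha_k^{-1})}{(1-\beta_k/\alpha_k)(1-p^{k-2}\alpha_k^{-2})}\cdot
\frac{\Delta^{j-1/2}\,\Gamma(j)^2\,L(f_k/K,\chi,j)}{2^{k-1}(2\pi)^{2j}(f_k,f_k)}
\]
for all large integers $k\equiv2 \pmod{2p-2}$ and $j\equiv1\pmod{p-1}$ with $k/2<j<k$ and $(k,j)$ $p$-adically close to $(2,1)$. It vanishes on the line $s=k/2$.
\end{theorem}

For $p\nmid\Delta$, this is a normalisation of the Rankin--Selberg function of Hida and Urban \cite{Urb,GPR}. We set $\mathscr L_p(f_\alpha,\chi,s)=\mathscr L_p(2,s)$.

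On the geometric side, let $\cO$ be the order of conductor $c$, let $H$ be its ring class field, and put $u=\#\cO^\times/2$.
Let $P_\chi,P_{\bar\chi}\in J_0(N)(H)\otimes\bar\Q$ be the $f$-isotypic Heegner points of \S\ref{ss:lattices}.
Let $\langle\ ,\ \rangle_\alpha$ be the cyclotomic $p$-adic height over $K$ attached to the $\alpha$-eigenline of Frobenius (\S\ref{ss:height}). Our main result is the following.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, whether $p$ is split, inert or ramified in $K$,
\[
\mathscr L_p'(f_\alpha,\chi,1)=\mathscr E_p(\alpha)\,\frac{\langle P_\chi,P_{\bar\chi}\rangle_\alpha}{u^2},
\qquad
\mathscr E_p(\alpha):=\frac{\mathscr E(1,1;\alpha^{-1})}{(1-\beta/\alpha)(1-\alpha^{-2})}\neq0 .
\]
\end{theorem}

Comparing the two roots gives a formula for the logarithms of Heegner points, of the kind predicted by Perrin-Riou \cite{PR93}. It also gives a $p$-adic criterion for analytic rank one.

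\begin{cor}\label{cor}
Suppose that $f$ comes from an elliptic curve $E/\Q$ without complex multiplication, and write $\log_fP=\int_P\omega_f$. There is a constant $\kappa\ne0$, depending only on $f$, $p$ and the ordering of the roots, such that
\[
\frac{\mathscr L_p'(f_\alpha,\chi,1)}{\mathscr E_p(\alpha)}-\frac{\mathscr L_p'(f_\beta,\chi,1)}{\mathscr E_p(\beta)}=\frac{\kappa}{u^2}\,\log_fP_\chi\cdot\log_fP_{\bar\chi}.
\]
Moreover, $L'(E/K,\chi,1)\ne0$ if and only if at least one of the two $p$-adic derivatives is non-zero.
\end{cor}

As in \cite{GZ,PR}, we compare two generating series.
The new point is Theorem \ref{thm:atp}. We write the local heights at $p$ as Coleman integrals of the forms $U^j\omega$, for a single overconvergent differential $\omega$. The choice of splitting of the Hodge filtration says precisely that $\omega$ has no component along $f_\alpha$, so compactness of $U$ gives the required decay. No bound on the slope is needed.

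Away from $p$, we use CM values of Borcherds products, following Kudla \cite{Kud}, Schofer \cite{Sch} and Bruinier--Yang \cite{BY}. As in \cite{YZZ}, each local term is matched only up to a form orthogonal to $f$. We get this from a growth estimate, which allows any conductor and any discriminant.

We do not treat $p=2$, critical stabilisations, higher weights or Shimura curves.

\medskip
\paragraph{\textbf{Notations}.}
We fix embeddings of $\bar\Q$ in $\C$ and $\C_p$, and extend all pairings $\bar\Q$-bilinearly.
We write $q=e^{2\pi i\tau}$, $v=\operatorname{Im}\tau$ and $d\mu$ for the hyperbolic measure. The Petersson product is $(g,g')=\int_{\Gamma_0(N)\backslash\mathfrak H}g\bar g'v^kd\mu$.
The quadratic character of $K$ is $\eta$, the norm is $\Nm$, and $h=\#\Pic\cO$.
A superscript $(M)$ on an $L$-function removes the Euler factors at primes dividing $M$.
We normalise $\log_pp=0$ and put $\langle n\rangle=\exp\log_pn$. Finally, $U=U_p$.

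\section{The Rankin--Selberg \texorpdfstring{$p$-adic $L$}{p-adic L}-function}

Since $D\nmid N$, the form $f$ does not have complex multiplication by $K$. We can therefore fix a prime $\ell_0\nmid cp$, inert in $K$, with $a_{\ell_0}(f)\neq0$.

\begin{definition}
An integer $m\geq1$ is \emph{admissible} if $(m,N)=1$ and $\ord_{\ell_0}m$ is odd. For two $q$-series, $G\approx G'$ means that their admissible coefficients agree.
A \emph{Hecke polynomial} is a polynomial in $U$ and the $T_\ell$ with $\ell\nmid N\ell_0p$. Hecke polynomials preserve $\approx$.
\end{definition}

Restricting to such indices avoids improper intersections, as in \cite{PR,Nek}.

\subsection{Generalities on Heegner points}\label{ss:lattices}

A point $y\in Y_0(N)(\C)$ is given by a pair of lattices in $\C$.
Let $L(y,y')$ be the group of $\mathbb R$-linear maps carrying the two lattices of $y$ into those of $y'$, with the signed degree $Q$ as quadratic form.
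Write $x=x_1+x_2$ with $x_1$ linear and $x_2$ antilinear over $\C$. The theta function
\[
\theta(\tau;y,y')=v\sum_{x\in L(y,y')}q^{Q(x_1)}\,\bar q^{\,-Q(x_2)}
\]
is invariant under $\Gamma_0(N)$.

Fix $\mathfrak n\subset\cO$ with $\cO/\mathfrak n\simeq\Z/N$. For an invertible $\cO$-ideal $\fa$, let $y_\fa=(\C/\fa\to\C/\fa\mathfrak n^{-1})$, a point defined over $H$. The divisors
\[
Z=\sum_{\fa\in\Pic\cO}\chi(\fa)\,y_\fa,\qquad Z'=\sum_{\fa\in\Pic\cO}\chi(\fa)^{-1}y_\fa
\]
have degree zero. The points $P_\chi$ and $P_{\bar\chi}$ are the $f$-isotypic components of their classes.

Let $L=L(y_\fa,y_{\fa\fc})$. Its linear elements form the lattice $\fc$, with $Q(x)=\Nm x/\Nm\fc$.
Its antilinear elements, with the form $Q/N$, form a negative definite even lattice $\Lambda$ of determinant $\Delta$. One has
\[
L=\{x_1+x_2:\ x_1\in\fc^\vee,\ x_2\in\mu(x_1)\}
\]
for an isomorphism $\mu\colon\fc^\vee/\fc\to\Lambda^\vee/\Lambda$.
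Indeed, at primes dividing $N$ the lattice $L$ is the sum of its two parts. At $\ell\nmid N$, up to scaling $Q$ by a unit, it is
\begin{equation}\label{eq:End}
\operatorname{End}_{\Z_\ell}(\cO_\ell)=\{z\mapsto x_1z+x_2\bar z:\ x_1\in\cO_\ell^\vee,\ x_1+x_2\in\cO_\ell\},\qquad \cO^\vee=\cO/\sqrt{-\Delta}.
\end{equation}
Since $\ell_0$ is inert, $Q(x_1)$ is never admissible. In particular, $Z$ and $T_mZ'$ have disjoint supports for admissible $m$.

\subsection{The Rankin--Selberg kernel}

For odd $\kappa$, let $E_\mu(\tau,s;\kappa)$, with $\mu\in\Lambda^\vee/\Lambda$, be the components of the Eisenstein series of weight $\kappa$ for the Weil representation of $\Lambda$. It is the sum over $\Gamma_\infty\backslash\mathrm{SL}_2(\Z)$ of the translates of $v^{(s+1-\kappa)/2}e_0$.
We recall the standard facts that we need \cite{KY,BY}.

The translate of $e_0$ by a matrix depends only on its bottom row modulo $\Delta$. Hence
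\begin{equation}\label{eq:god}
L^{(c)}(s+1,\eta)\,E_\mu(\tau,s;\kappa)=\frac12\sum_{(a,b)\ne(0,0)}\frac{\mathfrak g_\mu(a,b)\,v^{(s+1-\kappa)/2}}{(a\tau+b)^\kappa\,|a\tau+b|^{s+1-\kappa}},
\end{equation}
where $\mathfrak g_\mu$ is periodic modulo $\Delta$, is independent of $s$ and $\kappa$, and vanishes unless $\gcd(a,b,\Delta)=1$.

For $0<n\in Q(\mu)/N+\Z$ and a prime $\ell$, define the polynomial
\[
W_\ell(X)=(1-X)\sum_{i\geq0}\ell^{-i}\,\#\{x\in(\mu+\Lambda)/\ell^i\Lambda:\ Q(x)/N\equiv n\bmod\ell^i\}\,X^i .
\]
The $n$-th Fourier coefficient of $E_\mu$ is $\prod_\ell W_\ell(\ell^{-s})$ times an archimedean factor. At $s=\kappa-1$ this factor equals
\begin{equation}\label{eq:arch}
(-1)^{(\kappa+1)/2}\,\frac{(2\pi)^\kappa n^{\kappa-1}}{\Gamma(\kappa)\sqrt\Delta}.
\end{equation}
Put $W_\ell^*=W_\ell$ if $\ell\mid\Delta$. Otherwise put
\[
W_\ell^*=\frac{W_\ell}{1-\eta(\ell)X/\ell}=\sum_{i=0}^{\ord_\ell n}(\eta(\ell)X)^i .
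\]

Let $\rho_1,\rho_2$ be completely multiplicative functions with values in the units of a commutative $\bar\Q$-algebra. Define
\begin{equation}\label{eq:sigma}
\sigma_\mu(n;\rho_1,\rho_2)=\rho_2(n\Delta)\prod_\ell W_\ell^*\Bigl(\frac{\rho_1(\ell)}{\rho_2(\ell)}\Bigr)=\sum_{dd'=n\Delta}\mathfrak f_\mu(d,d')\,\rho_1(d)\rho_2(d'),
\end{equation}
and put $\sigma_\mu(n)=0$ if $n\notin Q(\mu)/N+\Z$.
Here $\mathfrak f_\mu$ is periodic modulo $\Delta$; it is a multiple of the Fourier transform of $\mathfrak g_\mu$ in the second variable.
For $\rho_1=1$ and $\rho_2(d)=d^{\kappa-1}$, the second equality follows by applying Lipschitz's formula to \eqref{eq:god}. As $\kappa\ge3$ is an arbitrary odd integer, it follows in general.

We now form the series
\begin{align*}
\bE(\tau,s;k)&=\frac1{2u}\sum_{\fc\in\Pic\cO}\chi(\fc)^{-1}\sum_{x\in\fc^\vee}q^{Q(x)}\,E_{\mu(x)}(N\tau,s;k-1),\\
G(\rho_1,\rho_2)&=\frac1{2u}\sum_{\fc\in\Pic\cO}\chi(\fc)^{-1}\sum_{x\in\fc^\vee}\ \sum_{n>0}\sigma_{\mu(x)}(n;\rho_1,\rho_2)\,q^{Q(x)+Nn}.
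\end{align*}
The first has weight $k$ and level $\Gamma_0(N)$. Let $G^\flat(\rho_1,\rho_2)$ be the part of the second in which $p\nmid n\Delta$.

\begin{prop}\label{prop:RS}
Let $k$ be even and $k/2<j<k$. There is a nearly holomorphic form $G_{k,j}$ of weight $k$ and level $\Gamma_0(N)$ whose $q$-expansion is $\approx G(d^{k-1-j},d^{j-1})$. For every newform $g$ of weight $k$ and level $\Gamma_0(N)$,
\[
(G_{k,j},g)=(-1)^{k/2}N^{j+1-k}\,\frac{\Delta^{j-1/2}\,\Gamma(j)^2}{2^{k-1}(2\pi)^{2j}}\,L(g/K,\chi,j).
\]
\end{prop}

\begin{proof}
Put $s=2j-k$ and $r=k-1-j$. With $\delta$ the Maass--Shimura operator,
\[
E_\mu(\tau,s;k-1)=(-4\pi)^r\,\frac{\Gamma(s+1)}{\Gamma(j)}\,\delta^rE_\mu(\tau,s;s+1).
\]
By \eqref{eq:arch}, the form
\[
G_{k,j}=(-1)^{k/2}\,\frac{\Gamma(j)\Delta^{j-1/2}}{2^{r}(2\pi)^j}\,L^{(c)}(s+1,\eta)\,\bE(\tau,s;k)
\]
has the stated expansion. The terms with $n=0$ do not affect admissible coefficients.

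Let $\theta_\fc=\sum_{x\in\fc}q^{Q(x)}$. If $\gamma\in\Gamma_0(N)$ has bottom row $(Na,b)$, the invariance of the theta function of $L$ gives $\theta_\fc|_1\gamma=\sum_x\mathfrak g_{\mu(x)}(a,b)q^{Q(x)}$.
By periodicity modulo $\Delta$, for any pair $(a,b)$ with $\gcd(a,b,\Delta)=1$ the right side is $\eta(e)\,\theta_\fc|_1\gamma$. Here $e=\gcd(Na,b)$ and $\gamma\in\mathrm{SL}_2(\Z)$ has bottom row $(Na,b)/e$.
Thus \eqref{eq:god} gives
\[
L^{(c)}(s+1,\eta)\,\bE(\tau,s;k)=N^{-r}\sum_{(e,c)=1}\frac{\eta(e)}{e^{s+1}}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(N/(e,N))}(\theta_\chi v^{-r})|_k\gamma ,
\]
where $\theta_\chi=\frac1{2u}\sum\chi(\fc)^{-1}\theta_\fc$ is the weight one newform attached to $\chi$.
The terms with $(e,N)>1$ have lower level, so they are orthogonal to $g$. Unfolding the others gives
\[
N^{-r}\,\frac{\Gamma(j)}{(4\pi)^j}\,L^{(Nc)}(s+1,\eta)\sum_m\frac{a_m(g)a_m(\theta_\chi)}{m^j}=N^{-r}\,\frac{\Gamma(j)}{(4\pi)^j}\,L(g/K,\chi,j).\qedhere
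\]
\end{proof}

\subsection{The Euler factor at \texorpdfstring{$p$}{p}}

The next identity generalises one of Perrin-Riou \cite{PR}. We use it both for the interpolation formula and for the derivative.

\begin{prop}\label{prop:euler}
Put $\varpi_i=\rho_i(p)$. Then
\[
U^4\,\mathscr E(\varpi_1,\varpi_2;U^{-1})\,G(\rho_1,\rho_2)\approx(U^4-\varpi_1\varpi_2U^2)\,G^\flat(\rho_1,\rho_2).
\]
\end{prop}

\begin{proof}
Let $m$ be admissible. The term $x=0$ does not contribute to $a_m(G)$, because $N\nmid m$.
Up to units, the other pairs $(\fc,x)$ correspond to the invertible fractional ideals $x\fc^{-1}\subset\cO^\vee$.
Put $a=Q(x)$, $\xi=m/a$ and $n=(m-a)/N$. Describing ideals by local generators, we get
\[
a_m(G)=\sum_{\xi\in\Q,\ \xi>1}\ \prod_\ell B_\ell,\qquad B_\ell=\rho_2(\ell)^{\ord_\ell(n\Delta)}\sum_z\chi_\ell(z)\,W^*_\ell\Bigl(\frac{\rho_1(\ell)}{\rho_2(\ell)}\Bigr).
\]
Here $z$ runs over $(\cO_\ell^\vee\cap K_\ell^\times)/\cO_\ell^\times$, subject to $\ord_\ell\Nm z=\ord_\ell a$.
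For $\ell\mid N$, the polynomial $W_\ell$ depends only on $\ord_\ell n$. For $\ell\nmid N$, by \eqref{eq:End}, it counts the solutions of
\[
\Nm(z+z')=(1-\xi)\Nm z,\qquad z'\in\cO_\ell .
\]
So $B_\ell$ depends only on $\xi$ and $\ord_\ell m$.

Fix $\xi$, and regard $B=B_p$ as a function of $e=\ord_pm$. Put $\nu=\ord_pn$ and $\nu_0=\ord_p\Delta$, and let $B^\flat=B\cdot1_{\nu=-\nu_0}$. With $S$ the shift $e\mapsto e-1$, it suffices to prove
\begin{equation}\label{eq:local}
\mathscr E(\varpi_1,\varpi_2;S)\,B=(1-\varpi_1\varpi_2S^2)\,B^\flat\qquad(e\geq4).
\end{equation}
If $\ord_p\xi>0$, then $\ord_pa=\nu=e-\ord_p\xi$. If $\ord_p\xi\leq0$, then $\ord_pa$ and $\nu$ exceed $e$ by non-negative constants, and the right side of \eqref{eq:local} vanishes.

\emph{Case $p\nmid\Delta$.} We have $B=b_1(\ord_pa)\,b_2(\nu)$, where
\[
\sum b_1(i)X^i=\prod_{\fp\mid p}(1-\chi(\fp)X^{\deg\fp})^{-1},\qquad \sum b_2(i)X^i=\frac1{(1-\eta(p)\varpi_1X)(1-\varpi_2X)}.
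\]
If $\ord_p\xi\le0$, this product of two linear recurrences is killed by $\mathscr E(\varpi_1,\varpi_2;S)$. If $\ord_p\xi>0$, then \eqref{eq:local} is Rankin's identity
\[
\sum b_1(i)b_2(i)X^i=\frac{1-\varpi_1\varpi_2X^2}{\mathscr E(\varpi_1,\varpi_2;X)}.
\]

\emph{Case $p\mid D$, $p\nmid c$.} Here $\nu_0=1$ and $\chi(\fp)^2=1$. Counting solutions gives $W_p=1$ if $\ord_pa=-1$, and $W_p=1+\eta_p(1-\xi)X^{\nu+1}$ if $\ord_pa\geq0$. In the latter case
\[
B=\chi(\fp)^{\ord_pa}\bigl(\varpi_2^{\nu+1}+\eta_p(1-\xi)\varpi_1^{\nu+1}\bigr).
\]
This settles $\ord_p\xi\le0$. If $\ord_p\xi>0$, then $\eta_p(1-\xi)=1$, and \eqref{eq:local} follows from
\[
1+\sum_{i\geq1}\chi(\fp)^i(\varpi_1^i+\varpi_2^i)X^i=\frac{1-\varpi_1\varpi_2X^2}{\mathscr E(\varpi_1,\varpi_2;X)} .
\]

\emph{Case $p\mid c$.} Here $\mathscr E=1$; assume $e\geq1$. Let $\cO'$ be the order of conductor $c/p$. The non-units of $\cO_p$ form the ideal $p\cO_p'$, and $\chi_p$ is non-trivial on $\cO_p'^\times$. Therefore
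\begin{equation}\label{eq:prim}
\sum_{z\in\cO_p^\vee/\cO_p^\times,\ \ord_p\Nm z=i}\chi_p(z)=\epsilon\cdot1_{i=-\nu_0},\qquad\epsilon=\chi_p(\sqrt{-\Delta})^{-1}.
\end{equation}
Let $\psi$ be the standard additive character of $\Q_p$, and give $\Z_p$ and $\cO_p$ volume one. For $z\in\cO_p^\vee$ we have $W_p=1+\sum_{i\geq1}J_i(z)X^i$, with
\[
J_i(z)=\int_{|b|=p^i}\int_{\cO_p}\psi\bigl(b(\Nm z'+\Tr(z\bar z')+\xi\Nm z)\bigr)\,dz'\,db .
\]
Translating $z'$ by $b^{-1}\cO_p$ shows that $J_i(z)=0$ for $z\notin\cO_p^\vee$.
We may thus sum $\chi_p(z)J_i(z)$ over all $z$ of the given norm valuation in $p^{-C}\cO_{K,p}$, for a large $C$.

The substitution $(z,z',b)\mapsto(tz,tz',b/\Nm t)$ preserves the phase. Taking $t\in\cO_p'^\times$ shows that the non-units $z'$ contribute zero. Taking $t\in\cO_p^\times$ reduces the units to $z'=1$, with a factor $1-1/p$.

With $\zeta=bz$, the phase becomes $\Tr\zeta+b+\xi\Nm\zeta/b$, and $\ord_p(\xi\Nm\zeta/b^2)=e\geq1$. So $b\mapsto b+\xi\Nm\zeta/b$ is an isometry of $\{|b|=p^i\}$. The integral over $b$ is therefore $-\psi(\Tr\zeta)$ for $i=1$, and $0$ for $i\ge2$.

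Finally, $1-1/p$ times the average of $\psi(\Tr\zeta)$ over $\zeta\cO_p^\times$ equals $1_{\cO_p^\vee}(\zeta)-p^{-1}1_{(p\cO_p')^\vee}(\zeta)$. The second term is $\cO_p'^\times$-invariant and contributes zero. By \eqref{eq:prim},
\[
B=\epsilon\,\bigl(1_{\ord_pa=-\nu_0}-\varpi_1\varpi_2\,1_{\ord_pa=2-\nu_0}\bigr).
\]
Here we used that $\nu=\ord_pa$ whenever one of them is less than $e$. This proves \eqref{eq:local}.
\end{proof}

\subsection{Families of nearly overconvergent forms}

We use two facts from \cite{Urb,AI,GPR}. Both hold over a small affinoid on which the weight $k$ is analytic.
\begin{enumerate}
\item Nearly overconvergent forms make up a union of Banach modules, which contain the overconvergent forms and specialise to spaces containing the nearly holomorphic forms of $p$-power level. They can be multiplied, they have $q$-expansions, and $U$ acts compactly.
Each bounded slope part has a finite filtration. Its $i$-th graded piece embeds in the overconvergent forms of weight $k-2i$, with $U$ and $T_\ell$ multiplied by $p^i$ and $\ell^i$.
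\item If $F=\sum_{p\nmid n}a_nq^n$ is an overconvergent family and $\nu$ is a small analytic parameter, then $\sum\langle n\rangle^\nu a_nq^n$ is the expansion of a nearly overconvergent family $\nabla^\nu F$. It interpolates the forms $\delta^\nu F$.
\end{enumerate}

Put $X=X_0(N)$. An overconvergent cusp form of weight two is a differential on a strict neighbourhood $Y$ of the ordinary locus, and it has a class in $H^1_\dR(Y)$.
The class map is surjective and Hecke equivariant. On $H^1_\dR(Y)$ one has $U=p\varphi^{-1}$, where $\varphi$ is Frobenius \cite{Col96}.

\begin{lemma}\label{lem:line}
The class of $f_\alpha$ is non-zero. The generalised eigenspace of $f_\alpha$ among nearly overconvergent forms of weight two and tame level $\Gamma_0(N)$ is a line.
\end{lemma}

\begin{proof}
The $f$-part of $H^1_\dR(X)\subset H^1_\dR(Y)$ contains an eigenvector with $U=\alpha$. It lifts to the generalised eigenspace of overconvergent forms, which is spanned by $f_\alpha$. This proves the first claim.

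For the second, we use the filtration in (1). A contribution from $i\ge2$ would have negative slope. A contribution from $i=1$ would give a non-constant overconvergent eigenfunction $F$. Then $dF$ would be a non-zero exact multiple of $f_\alpha$, which is impossible.
\end{proof}

By slope decomposition, this line extends near $k=2$ to a Hecke-stable direct summand of rank one, generated by $\mathbf f$.
Let $\lambda_k(F)$ be the coefficient of $\mathbf f$ in the projection of $F$ to this summand, and write $\lambda=\lambda_2$.
For a nearly holomorphic form $F$ of level $N$, the identity $(\alpha_k-\beta_k)f_k=\alpha_kf_{k,\alpha}-\beta_kf_{k,\beta}$ gives
\begin{equation}\label{eq:lambdacl}
\lambda_k(F)=\frac1{1-\beta_k/\alpha_k}\cdot\frac{(F,f_k)}{(f_k,f_k)}.
\end{equation}

The nearly overconvergent forms of weight two and slope at most $1$ make up a finite-dimensional space. Fix a Hecke polynomial $t$ that acts on it as the projector onto $f_\alpha$.
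Since $U$ is compact and $\ord_p\alpha\le1$, every nearly overconvergent $F$ of weight two satisfies
\begin{equation}\label{eq:limit}
\lim_{j\to\infty}\alpha^{-j}U^jtF=\lambda(F)f_\alpha .
\end{equation}
If $F$ is overconvergent, the limit holds in a Banach space of overconvergent forms containing $F$.
For an arbitrary $q$-series $F$, put
\[
\lambda^{(j)}(F)=\frac{a_{\ell_0p^j}(tF)}{\alpha^j\,a_{\ell_0}(f)} .
\]
This involves only finitely many coefficients of $F$, all admissible. It tends to $\lambda(F)$ when $F$ is nearly overconvergent.

\subsection{Interpolation formula}

Consider $G^\flat(k,s)=G^\flat(\langle d\rangle^{k-1-s},\langle d\rangle^{s-1})$. The series
\[
\sum_{p\nmid dd'}\mathfrak f_\mu(d,d')\,\langle d'\rangle^{2s-k}q^{dd'}
\]
is a combination of twists of $p$-depleted Eisenstein families, so it is overconvergent of weight $2s-k+1$.
To obtain $G^\flat(k,s)$ from these series, one applies $\nabla^{k-1-s}$, substitutes $q\mapsto q^N$, multiplies by classical theta series, sums, and applies $U_\Delta$.
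Hence $G^\flat(k,s)$ is a nearly overconvergent family of weight $k$ near $(2,1)$.

At the integer points of Theorem \ref{thm:L}, it arises from $G_{k,j}$ by averaging the Eisenstein factor over translations by elements of $\Z[1/p]$. So it has level $\Gamma_0(Np^r)$ for some $r$. These points are dense, so the family has tame level $\Gamma_0(N)$.

\begin{definition}
We put $\mathscr L_p(k,s)=-\langle N\rangle^{k-1-s}\,\lambda_k\bigl(G^\flat(k,s)\bigr)$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:L}]
Let $(k,j)$ be as in the statement. We may assume $a_{\ell_0}(f_k)\neq0$. On the finite-dimensional space of nearly holomorphic forms of level $Np^r$ and bounded order, the projector onto $f_{k,\alpha}$ is a Hecke polynomial. So $\lambda_k$ depends only on admissible coefficients, and Proposition \ref{prop:euler} gives
\[
(1-p^{k-2}\alpha_k^{-2})\,\lambda_k(G^\flat(k,j))=\mathscr E(p^{k-1-j},p^{j-1};\alpha_k^{-1})\,\lambda_k(G_{k,j}).
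\]
The interpolation formula follows from \eqref{eq:lambdacl} and Proposition \ref{prop:RS}. Uniqueness follows by density.

A positive number $n$ is not represented by $\Lambda\otimes\mathbb R$. By Hilbert reciprocity, it is not represented by $\Lambda\otimes\Q_\ell$ for some prime $\ell$, and then $W_\ell(1)=0$. Hence
\begin{equation}\label{eq:vanish}
\sigma_\mu(n;\rho,\rho)=0\qquad\text{for all }\rho,
\end{equation}
and so $G^\flat(k,k/2)=0$.
\end{proof}

\section{Heegner points and their \texorpdfstring{$p$}{p}-adic heights}

\subsection{The derivative of the kernel}

For a prime $\ell$, let $A_\ell$ and $A_\ell^\flat$ be defined like $G$ and $G^\flat$, with $\sigma_\mu(n)$ replaced by
\begin{equation}\label{eq:sigmal}
\sigma_\mu^{(\ell)}(n)=\sum_{dd'=n\Delta}\mathfrak f_\mu(d,d')\ord_\ell d'=-W_\ell^{*\prime}(1)\prod_{\ell'\ne\ell}W_{\ell'}^*(1).
\end{equation}
The second equality comes from differentiating \eqref{eq:sigma} and using \eqref{eq:vanish}. It shows that $\sigma^{(\ell)}_\mu(n)=0$ unless $\ell$ is the only prime at which $n$ is not represented. In particular, $A_\ell=0$ if $\ell$ splits in $K$.

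Put $A=\sum_\ell A_\ell\log_p\ell$, and define $A^\flat$ likewise. Over $\C_p[\varepsilon]/\varepsilon^2$, \eqref{eq:vanish} gives $G(1-\varepsilon\log_p,1+\varepsilon\log_p)=2\varepsilon A$, and similarly for $G^\flat$.
Thus $2A^\flat=\partial_sG^\flat(2,1)$ is nearly overconvergent. From the definition of $\mathscr L_p$ and Proposition \ref{prop:euler},
\begin{equation}\label{eq:der}
\mathscr L_p'(f_\alpha,\chi,1)=-2\lambda(A^\flat),\qquad U^4\,\mathscr E(1,1;U^{-1})\,A\approx(U^4-U^2)A^\flat .
\end{equation}

\subsection{The \texorpdfstring{$p$}{p}-adic height pairing}\label{ss:height}

We use the construction of Coleman and Gross \cite{CG}, which agrees with that of Nekov\'a\v{r} \cite{Bes}.

Let $Y$ be the complement in $X_{\C_p}$ of finitely many closed discs, lying in distinct residue discs. The subspace $H^1_\dR(X)\subset H^1_\dR(Y)$ has a unique Frobenius-stable complement. On that complement, the eigenvalues of $\varphi/p$ are roots of unity.
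The resulting projection $\Psi$ onto $H^1_\dR(X)$ is compatible with shrinking $Y$. It therefore applies to all differentials of the third kind.

By Lemma \ref{lem:line}, the class $(1-\varphi/\alpha)\omega_f$ of $f_\alpha$ is non-zero. So the line $\varphi=\alpha$ in the $f$-part of $H^1_\dR(X)$ is complementary to $\omega_f$.
Extend it to a complement $\mathcal W$ of the Hodge filtration that is stable under the $T_\ell$ with $\ell\nmid N$.
For a divisor $D_1$ of degree zero, let $\omega_{D_1}$ be the unique differential of the third kind with residue divisor $D_1$ and $\Psi(\omega_{D_1})\in\mathcal W$.

For divisors of degree zero over $H$ with disjoint supports, set
\begin{equation}\label{eq:height}
\langle D_1,D_2\rangle_\alpha=\frac1h\Bigl(\sum_{\iota\colon H\to\C_p}\int_{\iota D_2}\omega_{\iota D_1}-\sum_{w\nmid p}(D_1\cdot D_2)_w\log_p\Nm w\Bigr).
\end{equation}
The integrals are Coleman integrals. The symbol $(\ \cdot\ )_w$ is the intersection number on a regular model, after the usual correction by vertical divisors.
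The pairing descends to the Jacobian, and the $T_\ell$ are self-adjoint for it. Its restriction to the $f$-part depends only on $\alpha$.

By duality between cusp forms and the Hecke algebra,
\[
\mathcal F=\sum_{m\geq1}\langle Z,T_mZ'\rangle_\alpha\,q^m
\]
lies in $S_2(\Gamma_0(N))\otimes\C_p$. Its $f$-component is $\langle P_\chi,P_{\bar\chi}\rangle_\alpha f$.
Define series $\mathcal H$ and $I_\ell$, supported on admissible indices, by
\[
a_m(\mathcal H)=\frac1h\sum_\iota\int_{\iota T_mZ'}\omega_{\iota Z},\qquad a_m(I_\ell)\log\ell=\frac1h\sum_{w\mid\ell}(Z\cdot T_mZ')_w\log\Nm w .
\]
Then
\begin{equation}\label{eq:decomp}
\mathcal F\approx\mathcal H-\sum_\ell I_\ell\log_p\ell .
\end{equation}

We will need the theory of canonical subgroups at a prime $\ell\nmid N$; see \cite[Theorem 3.10.7]{Katz} and \cite[Theorem 3.3]{Buz}.
Let $\ha(y)$ be the truncated valuation of the Hasse invariant at $y$. Where the canonical subgroup exists, write $\bV y$ for the quotient by it, and $\bU y$ for the sum of the $\ell$ other quotients of degree $\ell$.
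Let $C_i$ be the correspondence of cyclic $\ell^i$-isogenies, so that $T_{\ell^i}=C_i+C_{i-2}+\cdots$.

Starting from a supersingular point, a cyclic chain of $\ell$-isogenies can use the canonical subgroup only a bounded number of times. After that, each step divides $\ha$ by $\ell$ and is dual to a canonical isogeny. Hence, for supersingular $y$ and large $i$,
\begin{equation}\label{eq:KL}
C_{i+1}y=\bU C_iy,\qquad\text{and}\qquad\ha=O(\ell^{-i})\ \text{on}\ C_iy .
\end{equation}

\subsection{Computations away from \texorpdfstring{$p$}{p}}

\begin{lemma}\label{lem:modular}
For each prime $\ell$ there is a form $g_\ell\in M_2(\Gamma_0(N))$ with $I_\ell-2u^2A_\ell\approx g_\ell$.
\end{lemma}

\begin{proof}
Let $(c_m)$ be a finitely supported family of integers, indexed by admissible $m$, such that $\sum c_ma_m$ vanishes on $M_2(\Gamma_0(N))$. By linear algebra, it suffices to show that $\sum c_ma_m$ kills $I_\ell-2u^2A_\ell$.

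By Serre duality, there is a modular function $\phi=\sum c_mq^{-m}+O(q)$ on $X$ that is regular away from $\infty$ and vanishes at the other cusps. Consider its regularised theta lift
\[
\Phi(y,y')=\int^{\mathrm{reg}}_{\Gamma_0(N)\backslash\mathfrak H}\phi(\tau)\,\theta(\tau;y,y')\,d\mu .
\]
By \cite[Theorem 13.3]{Bor}, $\Phi$ is $-4$ times the logarithm of the absolute value of a Borcherds product, whose divisor on $Y_0(N)^2$ is $\sum c_mT_m$.
So for divisors $D_1,D_2$ of degree zero, $\Phi(D_1,D_2)$ is $-2$ times the archimedean N\'eron symbol of $D_1$ and $\sum c_mT_mD_2$. This symbol is normalised by $\langle D_1,\operatorname{div}F\rangle=\log|F(D_1)|^2$.

The operator $\sum c_mT_m$ kills the Jacobian, so the divisor $\sum c_mT_mD_2$ is principal. Also $Z\otimes Z'$ is fixed by $\mathrm{Gal}(H/K)$. The product formula in $H$ therefore gives
\begin{equation}\label{eq:prodformula}
\Phi(Z,Z')=-2\sum_\ell\sum_mc_m\,a_m(I_\ell)\log\ell .
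\end{equation}

We now compute $\Phi(Z,Z')$ as in \cite{Sch,BY}. Fix $\fc$ and let $\fa$ vary in the pair $(y_\fa,y_{\fa\fc})$. This fixes the linear part of $L$. By Hilbert 90, it moves $\Lambda$ and its cosets through the whole genus.
By the Siegel--Weil formula \cite[\S2]{BY}, the average of the corresponding theta functions of weight $-1$ is $\frac12E_\mu(\tau,0;-1)$.

The lowering operator $\mathrm L=-2iv^2\partial_{\bar\tau}$ satisfies $\mathrm LE_\mu(\tau,s;1)=\frac s2E_\mu(\tau,s;-1)$. Writing $\bE'=\partial_s\bE(\tau,0;2)$, we obtain
\[
\theta(\tau;Z,Z')=2uh\cdot\mathrm L\,\bE' .
\]
By Stokes' theorem, $\Phi(Z,Z')$ is $2uh$ times the limit, as $v\to\infty$, of the constant Fourier coefficient of $\phi\,\bE'$.

The Eisenstein terms with $n<0$ decay exponentially. Those with $n=0$ do not occur, because $Q(x)$ is never admissible and $\phi$ has no constant term. By \eqref{eq:arch} and \eqref{eq:sigmal}, the terms with $n>0$ give
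\[
\Phi(Z,Z')=-\frac{2uh\cdot2\pi}{\sqrt\Delta\,L^{(c)}(1,\eta)}\sum_\ell\sum_mc_m\,a_m(A_\ell)\log\ell .
\]
The class number formula $L^{(c)}(1,\eta)=\pi h/(u\sqrt\Delta)$ shows that the constant in front is $-4u^2$.
Now compare with \eqref{eq:prodformula}. The numbers $\log\ell$ are linearly independent over $\bar\Q$ by Baker's theorem, so the lemma follows.
\end{proof}

\begin{prop}\label{prop:away}
The $f$-component of $g_\ell$ is zero.
\end{prop}

\begin{proof}
Suppose first that $\ell$ splits in $K$, so that $A_\ell=0$. The Heegner points have ordinary reduction at $w\mid\ell$, and reduction does not enlarge the $\Q$-vector space of homomorphisms between them. So no isogeny between the reductions has admissible degree, and the horizontal intersections vanish.

If $\ell\mid N$, the $\ell$-part of the level structure is connected for all the points involved, or \'etale for all of them, according as $w$ divides $\mathfrak n$ or not. They therefore lie in the smooth locus of one component, and there is no vertical correction (compare \cite[III.3]{GZ}).
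Thus $g_\ell\approx0$. Projecting onto $f$ by operators $T_{\ell'}$ with $\ell'\nmid N\ell_0$, and taking the coefficient $a_{\ell_0}$, proves the claim.

Now let $\ell$ be non-split, so that $\ell\nmid N$. Fix an admissible $m$. We show that
\begin{equation}\label{eq:growth}
a_{m\ell^{2j}}(g_\ell)=O(j^2)\qquad(j\to\infty)
\end{equation}
for the complex absolute value.

Consider a term $x$ that contributes to $a_{m\ell^{2j}}(A_\ell)$, and put $\xi=m\ell^{2j}/Q(x)$. Since $n$ is not represented at $\ell$, the number $1-\xi$ is not a norm from $K_\ell$. So $\ord_\ell\xi$ is bounded above, and $x\in\ell^{j-C}\fc^\vee$ for a constant $C$.
As $Q(x)<m\ell^{2j}$, there are $O(1)$ such $x$. Each contributes $O(j^2)$, by the divisor sum in \eqref{eq:sigmal}.

For $I_\ell$, the divisor $T_{m\ell^{2j}}Z'$ is a sum of $O(j)$ divisors $C_iT_{m_0}Z'$, where $m_0$ is the prime-to-$\ell$ part of $m$. Each is disjoint from $Z$.
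For large $i$, such a divisor has $O(\ell^i)$ points. By \eqref{eq:KL}, they have $\ha=O(\ell^{-i})$, which is smaller than the values of $\ha$ on $Z$.
The Hasse invariant is a local parameter on a fine moduli cover of $X$. So each of these points meets $Z$ with multiplicity $O(\ell^{-i})$. Hence $a_{m\ell^{2j}}(I_\ell)=O(j)$, which proves \eqref{eq:growth}.

Choose a polynomial in the $T_{\ell'}$, with $\ell'\nmid N\ell_0\ell$, that projects $M_2(\Gamma_0(N))$ onto $\C f$. If $bf$ is the $f$-component of $g_\ell$, then \eqref{eq:growth} gives $b\,a_{\ell_0\ell^{2j}}(f)=O(j^2)$.
The series $\sum_ja_{\ell_0\ell^{2j}}(f)X^j$ is a non-zero rational function. Its numerator has degree at most one, and its denominator has degree two with both roots of absolute value $1/\ell$. So its coefficients are not polynomially bounded, and $b=0$.
\end{proof}

\subsection{Computations at \texorpdfstring{$p$}{p}}

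In this subsection $\bU$, $\bV$ and $C_i$ refer to the prime $p$.
On differentials, $U$ is the trace along the Frobenius lift $\bV$. By functoriality of Coleman integration,
\[
\int_{\bU D_1}\omega=\int_{D_1}U\omega,\qquad\int_{T_nD_1}\omega=\int_{D_1}T_n\omega\quad(p\nmid n).
\]
Fix an embedding $\iota$ and drop it from the notation.

\begin{lemma}\label{lem:shape}
There are integers $e,j_0\geq1$, a divisor $Z''$ of degree zero, and a strict neighbourhood $Y$ of the ordinary locus containing $Z''$ in its interior, such that:
\begin{enumerate}
\item $(T_{p^{j+e}}-T_{p^j})Z'=\bU^{j-j_0}Z''$ for all $j\geq j_0$;
\item $\omega'=U^{j_0}(U^e-1)\,\omega_Z$ is holomorphic on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The non-split case.} The points of $Z$ are supersingular. So $\omega_Z$ is holomorphic on $Y=\{\ha\le r\}$ for small $r>0$, and so is $\omega'$.
Take $e=2$. Then $T_{p^{j+2}}-T_{p^j}=C_{j+2}$. By \eqref{eq:KL}, we can take $Z''=C_{j_0+2}Z'$ for any sufficiently large $j_0$.

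\emph{The split case.} The points of $Z$ and $Z'$ are ordinary CM points, and their forward orbits under $\bV$ are finite. Choose $e$ and $j_0$ with $\bV^{j_0+e}=\bV^{j_0}$ on both supports.
On ordinary points, $T_{p^j}=\sum_{a+b=j}\bU^a\bV^b$. The terms with $a\le j-j_0$ cancel in $(T_{p^{j+e}}-T_{p^j})Z'$. This gives (1), with $Z''=(T_{p^{j_0+e}}-T_{p^{j_0}})Z'$.
Near the ordinary locus, $\omega'$ has at most simple poles, with residue divisor $\bV^{j_0}(\bV^e-1)Z=0$. This gives (2).
\end{proof}

\begin{theorem}\label{thm:atp}
There is a polynomial $R$ with $R(\alpha)\neq0$ such that, for every polynomial $R_1$,
\[
\lim_{j\to\infty}\lambda^{(j)}\bigl(R_1(U)R(U)\mathcal H\bigr)=0 .
\]
\end{theorem}

\begin{proof}
It suffices to treat the contribution $\mathcal H_\iota$ of one embedding. Take $R(X)=X^{2j_0}(X^e-1)^2$. Since $\alpha$ has complex absolute value $\sqrt p$, we have $R(\alpha)\neq0$.

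Let $n$ be admissible and prime to $p$. By Lemma \ref{lem:shape},
\[
h\cdot a_{np^j}\bigl(R(U)\mathcal H_\iota\bigr)=\int_{(\bU^e-1)\bU^{j+j_0}T_nZ''}\omega_Z=\int_{Z''}U^jT_n\,\omega' .
\]
This identity matches the Hecke action on $q$-series with the Hecke action on $\omega'$. Hence
\[
h\,a_{\ell_0}(f)\cdot\lambda^{(j)}\bigl(R_1(U)R(U)\mathcal H_\iota\bigr)=\int_{Z''}\alpha^{-j}U^jt\,R_1(U)T_{\ell_0}\,\omega' .
\]
Coleman integration over $Z''$ is continuous on the Banach space of differentials on $Y$. By \eqref{eq:limit}, the right side tends to a multiple of $\lambda(\omega')$. It remains to show that $\lambda(\omega')=0$.

The projection of an exact form onto $f_\alpha$ is exact, while $f_\alpha$ is not exact. So $\lambda$ factors through $H^1_\dR(Y)$.
It satisfies $\lambda\circ U=\alpha\lambda$, so it kills $\ker\Psi$, where the eigenvalues of $U$ are roots of unity.
Therefore $\lambda(\omega')$ depends only on the $f$-component of
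\[
\Psi(\omega')=U^{j_0}(U^e-1)\Psi(\omega_Z).
\]
By the definition of $\omega_Z$, this component lies on the line $\varphi=\alpha$. On that line $U=p/\alpha=\beta$. As $\beta\neq\alpha$, we get $\lambda(\omega')=0$.
\end{proof}

\subsection{The Gross--Zagier formula}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:decomp} and Lemma \ref{lem:modular},
\[
\mathcal F\approx\mathcal H-2u^2A-\sum_\ell g_\ell\log_p\ell .
\]
For each admissible index, only finitely many $\ell$ contribute.
Apply the operator $R(U)\,U^4\mathscr E(1,1;U^{-1})$, then apply $\lambda^{(j)}$, and let $j\to\infty$.

The forms $g_\ell$ are classical, so they have slope at most $1$. By Proposition \ref{prop:away} they are killed by $t$.
The contribution of $\mathcal H$ tends to zero by Theorem \ref{thm:atp}.
By \eqref{eq:der}, the contribution of $-2u^2A$ tends to
\[
u^2R(\alpha)(\alpha^4-\alpha^2)\,\mathscr L_p'(f_\alpha,\chi,1).
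\]
By \eqref{eq:lambdacl}, the left side tends to
\[
R(\alpha)\,\alpha^4\,\mathscr E(1,1;\alpha^{-1})\,\frac{\langle P_\chi,P_{\bar\chi}\rangle_\alpha}{1-\beta/\alpha}.
\]
Dividing by $u^2R(\alpha)(\alpha^4-\alpha^2)$ gives the formula. The factor $\mathscr E_p(\alpha)$ is non-zero because $|\alpha|=\sqrt p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\eta_\alpha,\eta_\beta$ be the two Frobenius eigenvectors in the $f$-part of $H^1_\dR(X)$, normalised to have cup product $1$ with $\omega_f$. Then $\eta_\alpha-\eta_\beta=\kappa_0\,\omega_f$ with $\kappa_0\neq0$.

Up to a universal sign, the cup product of $\omega_f$ and $\Psi(\omega_{D_1})$ is $\int_{D_1}\omega_f$ \cite{CG}. So replacing $\alpha$ by $\beta$, and keeping the rest of $\mathcal W$, changes $\omega_{D_1}$ by $\pm\kappa_0\log_f(D_1)\,\omega_f$. By \eqref{eq:height},
\[
\langle P_\chi,P_{\bar\chi}\rangle_\alpha-\langle P_\chi,P_{\bar\chi}\rangle_\beta=\pm\frac{\kappa_0}h\sum_\iota\log_f(\iota P_\chi)\log_f(\iota P_{\bar\chi}).
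\]
The tensor $P_\chi\otimes P_{\bar\chi}$ is fixed by $\mathrm{Gal}(H/K)$, and complex conjugation exchanges its two factors. So all $2h$ terms are equal. Theorem \ref{thm:main} now gives the formula, with $\kappa=\pm2\kappa_0$.

By the complex Gross--Zagier formula for ring class characters \cite[Theorem 1.1]{CST}, $L'(E/K,\chi,1)\ne0$ if and only if $P_\chi\neq0$. This is equivalent to $P_{\bar\chi}\ne0$.
If the points vanish, then both $p$-adic derivatives vanish by Theorem \ref{thm:main}.

Suppose that they do not vanish. Since $\operatorname{End}E_{\bar\Q}=\Z$, the $p$-adic analytic subgroup theorem \cite{FP} shows that the logarithms of $\Z$-independent points of $E(H)$ are linearly independent over $\bar\Q$.
So $\log_fP_\chi$ and $\log_fP_{\bar\chi}$ are non-zero, and the two derivatives cannot both vanish.
\end{proof}

\end{document}
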